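\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[The Gaussian conjecture]{On the Gaussian conjecture for the spectrum of a fixed hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of Laplace eigenvalues of a closed hyperbolic surface in a smooth window of width $1/L$ at high energy. On every such surface the fluctuations become Gaussian as $L\to\infty$, once the contributions of at most $L^A$ lengths of closed geodesics are set aside. The Gaussian part is independent of the rest, and its variance is at least that of the GOE. No hypothesis on the length spectrum is needed. We also show that the remainder in Weyl's law is unbounded in the mean on every closed hyperbolic surface, with mean absolute value $\gg\sqrt{\log\log T}$ when the group has algebraic entries.
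\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a chaotic system are expected to fluctuate like those of a large random matrix \cite{BGS}. For time-reversible systems Berry \cite{Be} predicted that the variance of the number of eigenvalues in a short window generically follows the Gaussian Orthogonal Ensemble (GOE). Aurich--Bolte--Steiner \cite{ABS} conjectured that the fluctuations of the counting function are Gaussian. Closed hyperbolic surfaces are the basic test case.

Let $X=\Gamma\backslash\mathbb H$ be a closed, connected, orientable hyperbolic surface of area $|X|$. Write its eigenvalues as $\frac14+r_j^2$ with $r_j\in[0,\infty)\cup i(0,\frac12]$. Fix a real even function $f\neq0$ whose Fourier transform
\[
\hat f(x)=\frac1{2\pi}\int_\R f(y)e^{-ixy}\,dy
\]
is smooth and compactly supported. With $h(r)=f(L(r-\tau))+f(L(r+\tau))$, the quantity
\[
D_L(\tau)=\sum_j h(r_j)-\frac{|X|}{4\pi}\int_\R h(r)\,r\tanh(\pi r)\,dr
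\]
is the deviation from its smooth mean of the number of $r_j$ within about $1/L$ of $\tau$. We take $\tau$ uniformly from $[T,2T]$ and write $\PP_T$, $\E_T$ for the resulting probability and expectation. Let $\cN$ be a standard Gaussian. In its mesoscopic form the conjecture reads as follows (see \cite{Ru,RW}).

\begin{conj}\label{conj}
Let $T\to\infty$ and then $L\to\infty$. For every $X$, the variable $D_L$ divided by its standard deviation converges in law to $\cN$. For generic $X$ its variance tends to the GOE value
\[
\Sigma(f)^2=2\int_\R|x|\,\hat f(x)^2\,dx.
\]
\end{conj}

Rudnick \cite{Ru} proved Gaussian fluctuations for the modular surface, for $L=o(\log T)$. For arithmetic surfaces the variance is much larger than $\Sigma(f)^2$; see Luo--Sarnak \cite{LS}. More recent progress uses an average over surfaces of growing genus. This is the setting of Rudnick \cite{Ru2} and Rudnick--Wigman \cite{RW} for the Weil--Petersson measure, and of Naud \cite{Na} and Maoz \cite{Ma} for random covers. We know of no earlier result on the limiting law which applies to an arbitrary fixed surface.

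The difficulty can be seen from the trace formula. Let $\mathcal P$ be the set of unoriented primitive closed geodesics and let $\cL=\{k\ell_\gamma:\gamma\in\mathcal P,\ k\geq1\}$ be the set of lengths. Put
\[
m(\ell)=\#\{(\gamma,k):k\ell_\gamma=\ell\},\qquad
w(\ell)=\sum_{(\gamma,k):\,k\ell_\gamma=\ell}\frac{\ell_\gamma}{\sinh(\ell/2)}.
\]
Then
\begin{equation}\label{D}
D_L(\tau)=\frac2L\sum_{\ell\in\cL}w(\ell)\hat f(\ell/L)\cos(\tau\ell),
\end{equation}
a sum over exponentially many lengths. Its law depends on the multiplicities $m(\ell)$, which are always unbounded \cite{Ra2}, and on the linear relations between different lengths. Neither is understood in general.

Given a set $\cE_L\subset\cL$, let $H_L$ be the part of \eqref{D} with $\ell\in\cE_L$, and write
\[
G_L=D_L-H_L,\qquad \sigma_L^2=\frac2{L^2}\sum_{\ell\notin\cE_L}w(\ell)^2\hat f(\ell/L)^2 .
\]
Our main result establishes the Gaussian law on every surface, up to polynomially many terms.

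\begin{thm}\label{main}
Let $X$ be any closed hyperbolic surface. There is $A=A(X)$ and, for each large $L$, a set $\cE_L$ of at most $L^A$ lengths with the following properties. As $T\to\infty$ the pair $(G_L,H_L)$ converges in law to a pair $(G_L^*,H_L^*)$ of independent random variables. Moreover
\[
\sup_{x\in\R}\big|\PP(G_L^*\leq x\sigma_L)-\PP(\cN\leq x)\big|\ll\frac1L
\qquad\text{and}\qquad
\liminf_{L\to\infty}\sigma_L^2\geq\Sigma(f)^2 .
\]
\end{thm}

Adding an independent variable cannot make a law more concentrated. Hence the exceptional lengths play no role in one half of the random matrix prediction: at these scales, no hyperbolic surface has a spectrum more rigid than the GOE.

\begin{cor}\label{cor}
For every $X$, every $a>0$ and any closed intervals $I_L$ of length $2a$,
\[
\limsup_{L\to\infty}\ \limsup_{T\to\infty}\ \PP_T(D_L\in I_L)\leq\PP\big(|\Sigma(f)\,\cN|\leq a\big).
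\]
Also, for every $p>0$,
\[
\liminf_{L\to\infty}\ \lim_{T\to\infty}\E_T|D_L|^p\geq\Sigma(f)^p\,\E|\cN|^p .
\]
\end{cor}

Conjecture \ref{conj} predicts that these constants are best possible. The next theorem removes the exceptional set in two cases, and lets $L$ grow with $T$. We call $X$ \emph{algebraic} if $\Gamma$ is conjugate to a group of matrices with algebraic entries. Such surfaces are dense in moduli space and include all arithmetic surfaces.

\begin{thm}\label{second}
\begin{enumerate}
\item[(i)] One may take $\cE_L=\emptyset$ in Theorem \ref{main} if $m(\ell)\ll e^{c\ell}$ for some $c<\frac12$, or if $\Gamma$ is derived from a quaternion algebra.
\item[(ii)] If $X$ is algebraic, then $G_L/\sigma_L$ converges in law to $\cN$ whenever $L,T\to\infty$ with $L=o(\log T)$.
\end{enumerate}
\end{thm}

The method also applies to the sharp counting function. Let
\[
R(t)=\#\{j:r_j\in[0,t]\}-\frac{|X|}{4\pi}t^2\qquad(t\geq0),
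\]
and put $R(t)=0$ for $t<0$. Hejhal \cite{He} and Randol \cite{Ra1} showed that $R(t)=\Omega((\log t)^{1/2-\epsilon})$. Jakobson--Polterovich--Toth \cite{JPT} proved $\Omega$-results in variable negative curvature. These theorems exhibit large values only at rare $t$. The lower bounds for the mean of $|R|$ in \cite{JPT} concern dimensions at least three, where they come from the heat invariants. For surfaces we prove the following.

\begin{thm}\label{weyl}
\begin{enumerate}
\item[(i)] For every $X$ and all fixed $B\geq4$ and $U>0$, the set of $\tau>0$ with
\[
\int_\R\frac{|R(\tau+v)|}{(1+|v|)^B}\,dv\leq U
\]
has density zero. In particular $\frac1T\int_0^T|R(t)|\,dt\to\infty$.
\item[(ii)] If $X$ is algebraic, then $\frac1T\int_0^T|R(t)|\,dt\gg\sqrt{\log\log T}$ for all large $T$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove Conjecture \ref{conj} in full. We cannot exclude that, on some surface, a few lengths of multiplicity about $e^{\ell/2}$ or more dominate \eqref{D}. We also give no upper bound for the variance of a generic surface. The order in Theorem \ref{weyl}(ii) is that of Selberg's theorem for the zeros of $\zeta(s)$ \cite{Se}, whereas Berry's heuristics suggest $\sqrt{\log T}$ for generic $X$.
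\end{rem}

The proofs rest on two facts about the length spectrum. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\mathrm{SL}_2(\R)$, and let $K$ be the finitely generated field generated by its matrix entries. For $\ell\in\cL$ the number $e^{\ell/2}$ is an eigenvalue of an element of $\widetilde\Gamma$, so it has degree at most two over $K$. For each field $E$ with $[E:K]\leq2$ we define the \emph{class}
\[
\cL_E=\{\ell\in\cL:K(e^{\ell/2})=E\},
\]
and we let $\Lambda_E$ be the additive group which it generates.

\begin{prop}\label{indep}
The sum of the subgroups $\Lambda_E$ of $\R$ is direct.
\end{prop}

\begin{prop}\label{sparse}
There is $r=r(X)$ such that $\#\{\ell\in\cL_E:\ell\leq x\}\ll x^r$ for $x\geq1$, uniformly in $E$.
\end{prop}

Thus all linear relations come from within classes, and each class is small. The sum \eqref{D} therefore splits into independent blocks, each with polynomially many frequencies. We have no control over the sizes of the blocks, but there are only $O(L)$ relevant dyadic sizes. We locate the largest size which occurs many times and discard the few blocks which are larger. This leads to the following statement.

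\begin{prop}\label{decomp}
Fix $C_0,c_0>0$, and let $L$ be large and $\theta\in\R$. Let $\psi$ be a real $C^1$ function on $(0,\infty)$ which vanishes on $(C_0L,\infty)$ and satisfies
\[
|\psi|,\,|\psi'|\leq1,\qquad V:=\int_{\sqrt L}^\infty x\psi(x)^2\,dx\geq c_0 .
\]
Put $b_\ell=w(\ell)\psi(\ell)$ and $S(\tau)=\sum_{\ell\in\cL}b_\ell\cos(\tau\ell+\theta)$. There is a set $\cE$ of $O(L^{2r+3})$ lengths for which the following holds. Let $H$ be the part of $S$ with $\ell\in\cE$, let $G=S-H$, and let $\sigma^2=\frac12\sum_{\ell\notin\cE}b_\ell^2$. Then:
\begin{enumerate}
\item[(a)] as $T\to\infty$, the pair $(G,H)$ converges in law to a pair $(G^*,H^*)$ of independent variables of mean zero;
\item[(b)] $\sup_x|\PP(G^*\leq x\sigma)-\PP(\cN\leq x)|\ll1/L$, and $\E|G^*/\sigma|^k\leq2k^{k/2}$ for $1\leq k\leq L$;
\item[(c)] $\sigma^2\geq V-o(1)$ as $L\to\infty$.
\end{enumerate}
\end{prop}

Theorem \ref{main} is the case $\theta=0$, $\psi(x)=\frac2L\hat f(x/L)$, for which $V\to4\int_0^\infty x\hat f(x)^2dx=\Sigma(f)^2$. To deduce Corollary \ref{cor}, condition on $H_L^*$. This gives
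\[
\PP(G_L^*+H_L^*\in I_L)\leq\sup_{y\in\R}\PP(|G_L^*-y|\leq a)\leq\PP(|\sigma_L\cN|\leq a)+O(1/L),
\]
which is the first assertion. The second follows on integrating the tails and applying Fatou's lemma.

Several of the ingredients have precedents. Heath-Brown \cite{HB} grouped frequencies by quadratic fields in the divisor and circle problems. Rudnick \cite{Ru} did so for the modular surface, together with a Liouville inequality, and Theorem \ref{second} extends his argument. Galois-theoretic proofs of the multiplicative independence of eigenvalues appear in the work of Prasad--Rapinchuk \cite{PR}. Proposition \ref{sparse} adapts the proof of Dirichlet's unit theorem to finitely generated rings. For Theorem \ref{weyl}(ii) we replace the exponential of a sum over lengths by a short Taylor polynomial, a device familiar for sums over primes (see Radziwi\l\l\ \cite{Rad}).

Section \ref{s:tools} recalls the trace formula and sets up the limiting model. Propositions \ref{indep} and \ref{sparse} are proved in section \ref{s:fields}, and Proposition \ref{decomp} in section \ref{s:gauss}. Sections \ref{s:second} and \ref{s:weyl} contain the proofs of Theorems \ref{second} and \ref{weyl}. Implied constants may depend on $X$, $f$ and the other fixed parameters.

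\section{Background and the limiting model}\label{s:tools}

We use two standard results, for which see \cite[Chapter 9]{Bu} or \cite{He}. The first is Selberg's trace formula: if $h$ is even and $\hat h\in C_c^\infty(\R)$, then
\begin{equation}\label{trace}
\sum_jh(r_j)=\frac{|X|}{4\pi}\int_\R h(r)\,r\tanh(\pi r)\,dr+\sum_{\ell\in\cL}w(\ell)\hat h(\ell).
\end{equation}
This gives \eqref{D}. The second is the prime geodesic theorem in the form
\begin{equation}\label{pgt}
2\,\#\{\gamma\in\mathcal P:\ell_\gamma\leq x\}=\operatorname{li}(e^x)+\sum_{3/4<s_j<1}\operatorname{li}(e^{s_jx})+O(e^{3x/4}),
\end{equation}
where the finite sum is over the eigenvalues of the form $s_j(1-s_j)$. The main terms in \eqref{pgt} are continuous, and the iterates of length at most $x$ number $O(e^{x/2})$. Hence
\begin{equation}\label{mult}
m(\ell)\ll e^{3\ell/4},\qquad \sum_{\ell\leq x}w(\ell)\ll e^{x/2}.
\end{equation}

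Fix a finite symmetric generating set of $\widetilde\Gamma$. Since $X$ is compact, a closed geodesic of length $\ell$ is represented by an element which moves a fixed base point by at most $\ell+O(1)$. By the \v Svarc--Milnor lemma, this element is a word of length $O(\ell)$. Thus
\begin{equation}\label{word}
e^{\ell/2}+e^{-\ell/2}=\operatorname{tr}g\quad\text{for some word $g\in\widetilde\Gamma$ of length $O(\ell)$, with $\|g\|\ll e^{\ell/2}$.}
\end{equation}

Let $\Lambda$ be the group generated by $\cL$, with the discrete topology. Let $Z$ be a random character of $\Lambda$ distributed according to Haar measure. To a finite sum $P(\tau)=\sum_{s\in\Lambda}c_se^{i\tau s}$ we attach the random variable
\[
P^*=\sum_{s\in\Lambda}c_sZ(s).
\]
The map $P\mapsto P^*$ respects products and complex conjugation, and $\E_TP\to c_0=\E P^*$ as $T\to\infty$. All the variables involved are bounded. By the method of moments, any finite family of such sums $P$ converges jointly in law to the corresponding family $P^*$.

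\section{Lengths and quadratic fields: Proof of Propositions \ref{indep} and \ref{sparse}}\label{s:fields}

\begin{proof}[Proof of Proposition \ref{indep}]
Let $E_1,\dots,E_n$ be distinct, and suppose that $x_1+\dots+x_n=0$ with $x_i\in\Lambda_{E_i}$. The compositum of the $E_i$ is Galois over $K$. Call its group $\Delta$, and let $\chi_i:\Delta\to\{\pm1\}$ be the character whose kernel has fixed field $E_i$. These characters are distinct. One of them is trivial if $K$ is among the $E_i$.

If $\ell\in\cL_{E_i}$ and $E_i\neq K$, then the conjugate of $e^{\ell/2}$ over $K$ is $e^{-\ell/2}$. So in every case $\delta(e^{\ell/2})=e^{\chi_i(\delta)\ell/2}$ for $\delta\in\Delta$. By multiplicativity, $\delta(e^{x_i/2})=e^{\chi_i(\delta)x_i/2}$. Applying $\delta$ to $\prod_ie^{x_i/2}=1$ and taking logarithms, we obtain
\[
\sum_{i=1}^n\chi_i(\delta)x_i=0\qquad(\delta\in\Delta).
\]
Orthogonality of characters now shows that each $x_i$ is zero.
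\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Apply Noether normalisation to the $\Q$-algebra generated by the entries of the generators, and clear denominators. This gives algebraically independent $z_1,\dots,z_d\in K$, with $d\geq0$, and an integer $N\geq1$ such that all entries of $\widetilde\Gamma$ are integral over
\[
\mathcal B=\Z[1/N][z_1,\dots,z_d].
\]
Let $F=\Q(z_1,\dots,z_d)$ and $n=2[K:F]$. We use the following finite set of absolute values $|\cdot|_v$ on $F$:
\begin{itemize}
\item the usual one, coming from $F\subset\R$;
\item the non-archimedean one $e^{\deg}$, where $\deg$ is the total degree;
\item the $p$-adic Gauss norm, for each prime $p\mid N$.
\end{itemize}
Fix an extension of each of them to an algebraic closure $\overline F$.

Let $E$ be given. There are at most $n$ embeddings $\iota:E\to\overline F$ over $F$. Their restrictions to $K$ lie in a finite set which does not depend on $E$. Take $\ell\in\cL_E$ with $\ell\leq x$, and put $u=e^{\ell/2}$. By \eqref{word}, both $u$ and $u^{-1}$ are roots of $Y^2-tY+1$, where $t$ is the trace of a word of length $O(x)$. So $u^{\pm1}$ are integral over $\mathcal B$, and $|\iota(t)|_v\leq e^{O(x)}$ for all $\iota$ and $v$. It follows that the vector
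\[
\lambda(u)=\big(\log|\iota(u)|_v\big)_{\iota,v}
\]
lies in a cube of side $O(x)$. The dimension of this cube is at most a number $r$ independent of $E$. Cover it by $O(x^r)$ boxes of side $1/(2n)$. It suffices to show that each box contains $\lambda(u)$ for only $O(1)$ values of $u$.

Suppose that $\lambda(u)$ and $\lambda(u')$ lie in the same box. Then $y=u/u'$ is integral over $\mathcal B$, and $|\iota(y)|_v\leq e^{1/(2n)}$ for all $\iota$ and $v$. Let $c$ be a coefficient of the minimal polynomial of $y$ over $F$. Since $\mathcal B$ is integrally closed, $c\in\mathcal B$. Up to sign, $c$ is an elementary symmetric function of at most $n$ numbers $\iota(y)$. So $|c|_v\leq e^{1/2}<2$ for each non-archimedean $v$.

The degree valuation now shows that $c\in\Z[1/N]$, and the $p$-adic norms show that $c\in\Z$. The archimedean absolute value gives $|c|\leq2^ne^{1/2}$. Hence $y$ is a root of one of finitely many polynomials, and this finite set does not depend on $E$ or $x$.
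\end{proof}

\section{The Gaussian part: Proof of Proposition \ref{decomp}}\label{s:gauss}

\subsection{Independent blocks}
For each class put
\[
S_E(\tau)=\sum_{\ell\in\cL_E}b_\ell\cos(\tau\ell+\theta),\qquad
M_E=\sum_{\ell\in\cL_E}|b_\ell|,\qquad
v_E=\frac12\sum_{\ell\in\cL_E}b_\ell^2 .
\]
Only finitely many of these are non-zero. By Proposition \ref{indep}, the dual of $\Lambda$ is the product of the duals of the $\Lambda_E$. So the variables $S_E^*$ are independent. Since lengths are positive, $S_E^*$ has mean zero and variance $v_E$. Also $|S_E^*|\leq M_E$.

\begin{lem}\label{clt}
Let $\cC$ be a set of classes, and let $\cE$ be the set of lengths $\ell\leq C_0L$ which belong to them. Suppose that $\sigma>0$ and that $M_E\ll\sigma/L$ for all $E\notin\cC$. Then (a) and (b) of Proposition \ref{decomp} hold for large $L$.
\end{lem}

\begin{proof}
We have $G^*=\sum_{E\notin\cC}S_E^*$ and $H^*=\sum_{E\in\cC}S_E^*$, which gives (a). By the Berry--Esseen theorem, the supremum in (b) is
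\[
\ll\sigma^{-3}\sum_{E\notin\cC}\E|S_E^*|^3\leq\sigma^{-1}\max_{E\notin\cC}M_E\ll1/L.
\]
If $z$ is real and $|z|M_E\leq\sigma$, then $\E\exp(zS_E^*/\sigma)\leq\exp(z^2v_E/\sigma^2)$. Hence $\E\exp(z|G^*|/\sigma)\leq2e^{z^2}$ for $0<z\leq\sqrt L$. The moment bound follows from the inequality $|y|^k\leq(k/ez)^ke^{z|y|}$ with $z=\sqrt k$.
\end{proof}

\subsection{Choosing the exceptional classes}
By Proposition \ref{sparse}, each class contains at most $n_L\ll L^r$ lengths up to $C_0L$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
v_E\geq M_E^2/(2n_L).
\end{equation}
For integers $j\geq0$ let
\[
\cC_j=\{E:\ 2^j/L<M_E\leq2^{j+1}/L\}.
\]
By \eqref{mult} we have $M_E\ll e^{C_0L/2}$, so $\cC_j$ is empty unless $j\ll L$. Let $J$ be the largest $j$ with $\#\cC_j\geq n_LL^2$, and put $J=-1$ if there is no such $j$. Define
\[
\cC=\bigcup_{j>J}\cC_j,
\]
and let $\cE$ be as in Lemma \ref{clt}. Then $\#\cC\ll n_LL^3$, and so $\#\cE\ll L^{2r+3}$.

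\subsection{The variance}
Since $w(\ell)$ is a sum of positive terms,
\[
\sigma^2\geq\frac12\sum_{\substack{\gamma\in\mathcal P\\ \ell_\gamma\geq\sqrt L,\ \ell_\gamma\notin\cE}}
\Big(\frac{\ell_\gamma\psi(\ell_\gamma)}{\sinh(\ell_\gamma/2)}\Big)^2 .
\]
By \eqref{mult}, a single length $\ell\in[\sqrt L,C_0L]$ would contribute $\ll m(\ell)\ell^2e^{-\ell}\ll L^2e^{-\sqrt L/4}$ to this sum. Dropping the condition $\ell_\gamma\notin\cE$ therefore changes the sum by $O(L^{2r+5}e^{-\sqrt L/4})=o(1)$. By \eqref{pgt} and partial summation, the resulting expression is
\[
\frac12\int_{\sqrt L}^\infty\Big(\frac{x\psi(x)}{\sinh(x/2)}\Big)^2\frac{e^x}{2x}\,dx+o(1)=V+o(1).
\]
This proves (c). In particular $\sigma\gg1$.

\subsection{Completion of the proof}
Every $E\notin\cC$ has $M_E\leq2^{J+1}/L$. If $J=-1$, this is $\ll\sigma/L$ because $\sigma\gg1$. If $J\geq0$, then the classes of $\cC_J$ lie outside $\cC$, and \eqref{cs} gives
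\[
\sigma^2\geq\sum_{E\in\cC_J}v_E\geq n_LL^2\cdot\frac{(2^J/L)^2}{2n_L}=2^{2J-1}.
\]
So again $M_E\ll\sigma/L$. Lemma \ref{clt} now gives (a) and (b). \qed

\section{Special surfaces: Proof of Theorem \ref{second}}\label{s:second}

\subsection{Removing the exceptional set}
Take $\psi(x)=\frac2L\hat f(x/L)$ and $\cC=\emptyset$. Making $\cE$ smaller only increases $\sigma$, so the lower bound (c) still holds. By Lemma \ref{clt}, it suffices to check that $M_E\ll\sigma/L$ for every $E$.

First suppose that $m(\ell)\ll e^{c\ell}$ with $c<\frac12$. Then $w(\ell)\ll\ell e^{(c-1/2)\ell}$, and Proposition \ref{sparse} gives
\[
M_E\ll\frac1L\sum_{n\geq1}n^{r+1}e^{(c-1/2)n}\ll\frac1L\ll\frac\sigma L .
\]

Now suppose that $\Gamma$ is derived from a quaternion algebra. Thus $\widetilde\Gamma$ lies in the norm one units of an order in a division algebra $(\alpha,\beta)$ over a totally real number field $k$, and the algebra splits at exactly one real place. We may take $\alpha,\beta\in\mathcal O_k$. Write the element in \eqref{word} as $g=a+bi+cj+dij$. Its coordinates lie in $q^{-1}\mathcal O_k$ for a fixed integer $q$. They are $O(e^{\ell/2})$ at the split place and $O(1)$ at the other real places.

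There are $O(e^{\ell/2})$ elements of $q^{-1}\mathcal O_k$ with these bounds. Since $a=\cosh(\ell/2)$, there are $O(e^{x/2})$ lengths up to $x$. For a given $\ell$ there are $O(e^{\ell/2})$ choices of $b$. The remaining coordinates satisfy
\[
c^2-\alpha d^2=(a^2-\alpha b^2-1)/\beta .
\]
This is a norm equation in the field $k(\sqrt\alpha)$. By the divisor bound and Dirichlet's unit theorem, it has $O_\epsilon(e^{\epsilon\ell})$ solutions of the given size. Hence $m(\ell)\ll_\epsilon e^{(1/2+\epsilon)\ell}$. Proposition \ref{sparse} then gives $M_E\ll_\epsilon e^{\epsilon L}$ for every $\epsilon>0$.

Choose $x_0>0$ with $\hat f(x_0)\neq0$. The interval $[x_0L,x_0L+1]$ contains $O(e^{x_0L/2})$ lengths, and by \eqref{pgt} their weights $w(\ell)$ sum to $\gg e^{x_0L/2}$. By the Cauchy--Schwarz inequality, $\sigma^2\gg L^{-2}e^{x_0L/2}$. This completes the proof of (i).

\subsection{A quantitative comparison with the model}
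For algebraic $X$ we may conjugate $\Gamma$ so that $K$ is a number field.

\begin{lem}\label{liouville}
Let $X$ be algebraic, fix $C_1>0$, and let $x\geq1$ and $n\geq1$. Suppose that $P_1,\dots,P_n$ are sums of the form $\sum_{\ell\leq x}(c_\ell e^{i\tau\ell}+c'_\ell e^{-i\tau\ell})$, each with $\sum_\ell(|c_\ell|+|c_\ell'|)\leq e^{C_1x}$. Then
\[
\E_T[P_1\cdots P_n]=\E[P_1^*\cdots P_n^*]+O\big(T^{-1}\exp(C\,2^nnx)\big),
\]
where $C$ and the implied constant depend only on $X$ and $C_1$.
\end{lem}

\begin{proof}
We have $|\E_Te^{i\tau s}|\leq2/(T|s|)$ for $s\neq0$. So it suffices to prove that a non-zero sum $s=\pm\ell_1\pm\dots\pm\ell_n$ of lengths $\ell_i\leq x$ satisfies $|s|\geq\exp(-O(2^nnx))$.

By \eqref{word} there is a positive integer $Q\leq e^{O(x)}$ such that each $Qe^{\pm\ell_i/2}$ is an algebraic integer whose conjugates have modulus at most $e^{O(x)}$. Hence $Q^n(e^{s/2}-1)$ is a non-zero algebraic integer of degree at most $2^n[K:\Q]$, whose conjugates have modulus at most $e^{O(nx)}$. Its norm has modulus at least one, and the required bound follows.
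\end{proof}

Let $Y=G_L/\sigma_L$. By \eqref{mult} and $\sigma_L\gg1$, the coefficients of $Y$ have absolute sum $e^{O(L)}$. For fixed $n$ and $L=o(\log T)$, Lemma \ref{liouville} gives $\E_TY^n=\E(Y^*)^n+o(1)$. By (b), the variables $Y^*$ converge in law to $\cN$ and have bounded moments of each order. So $\E(Y^*)^n\to\E\,\cN^n$, and the method of moments proves (ii). \qed

\section{The Weyl remainder: Proof of Theorem \ref{weyl}}\label{s:weyl}

\subsection{A convolution formula}
Fix a smooth even function $\eta$ with $0\leq\eta\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\kappa(v)=\frac1{2\pi}\int\eta(x)e^{ivx}dx$. For $L\geq4$ define
\[
\omega(x)=\eta(x/L)-\eta(x/\sqrt L),\qquad
\kappa_L(v)=L\kappa(Lv)-\sqrt L\,\kappa(\sqrt Lv),
\]
and
\[
S_L(\tau)=\sum_{\ell\in\cL}w(\ell)\frac{\omega(\ell)}{\pi\ell}\sin(\tau\ell).
\]

\begin{lem}\label{conv}
Uniformly for $4\leq L\leq\log\tau$,
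\[
\int_\R R(\tau+v)\kappa_L(v)\,dv=S_L(\tau)+O(1).
\]
\end{lem}

\begin{proof}
Define $\phi$ by $\hat\phi(x)=\omega(x)/(2\pi ix)$, so that $\phi'=\kappa_L$. The function $\hat\phi$ is supported in $\sqrt L\leq|x|\leq2L$, and its derivatives are bounded uniformly in $L$. Hence, for every fixed $B$,
\[
\phi(z)\ll Le^{2L|\Im z|}(1+|z|)^{-B}.
\]
Apply \eqref{trace} to $h(r)=\phi(r-\tau)+\phi(-r-\tau)$, for which $\hat h(x)=-\omega(x)\sin(\tau x)/(\pi x)$. The sum over lengths is then $-S_L(\tau)$.

By the bound for $\phi$, each of the following costs $O(1)$: omitting the imaginary $r_j$, omitting the terms $\phi(-r-\tau)$ with $r\geq0$, and replacing $\tanh(\pi r)$ by $1$ for $r\geq0$. We obtain
\[
\int_{[0,\infty)}\phi(r-\tau)\,dR(r)=-S_L(\tau)+O(1).
\]
An integration by parts completes the proof.
\end{proof}

We apply Proposition \ref{decomp} to $S_L$, with $\theta=-\pi/2$ and $\psi(x)=\omega(x)/(\pi x)$. Since $\omega=1$ on $[2\sqrt L,L]$, we have $V\gg\log L$. This gives a decomposition $S_L=G+H$ with
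\begin{equation}\label{sigma}
\sigma\gg\sqrt{\log L}.
\end{equation}

\subsection{Arbitrary surfaces}
Let $\mathcal M(\tau)$ denote the integral in Theorem \ref{weyl}(i). Uniformly in $L$,
\[
\int_0^1|\kappa_L(u-v)|\,dv\ll(1+|u|)^{-B}.
\]
Lemma \ref{conv} therefore gives
\begin{equation}\label{local}
\int_0^1|S_L(\tau+v)|\,dv\ll\mathcal M(\tau)+1\qquad(4\leq L\leq\log\tau).
\end{equation}
Suppose that $\mathcal M(\tau)\leq U$. By \eqref{local}, we have $|S_L(\tau+v)|\leq U'$ for at least half of all $v\in[0,1]$, where $U'$ does not depend on $L$. Fix a large $L$. By Fubini's theorem, parts (a) and (b) of Proposition \ref{decomp}, and \eqref{sigma},
\[
\limsup_{T\to\infty}\PP_T(\mathcal M\leq U)\leq2\,\PP(|G^*+H^*|\leq U')\ll\frac{U'}{\sqrt{\log L}}+\frac1L .
\]
Letting $L\to\infty$ shows that the set in question has density zero.

Finally, $R(t)\ll1+t^2$ and $B\geq4$, so
\begin{equation}\label{mean}
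\E_T\mathcal M\ll\frac1T\int_0^{3T}|R(t)|\,dt+1.
\end{equation}
The left side tends to infinity, and this completes the proof of (i).

\subsection{Algebraic surfaces}
Take $L=\sqrt{\log T}$. By \eqref{local} and \eqref{mean}, it suffices to prove that
\begin{equation}\label{goal}
\E_T|S_L|\gg\sqrt{\log L}.
\end{equation}
Suppose first that some coefficient $b_\ell$ of $S_L$ is at least $L$. Lemma \ref{liouville} with $n=2$ gives
\[
\E_T[S_L(\tau)\sin(\tau\ell)]=b_\ell/2+o(1),
\]
and \eqref{goal} follows.

We may therefore assume that $0\leq b_\ell<L$ for all $\ell$. Then $|H(\tau)|\leq L^{A'}$ for all $\tau$, with a fixed $A'$. Put $Y=G/\sigma$. We shall correlate $S_L$ with the bounded function $e^{iY}$.

Let $k$ be the even integer in $[\log L,\log L+2)$, and let $e_k(y)=\sum_{j<k}(iy)^j/j!$. For real $y$ we have $|e^{iy}-e_k(y)|\leq y^k/k!$. Hence
\begin{equation}\label{taylor}
\big|S_Le^{iY}-S_Le_k(Y)\big|\leq\big(\sigma(1+Y^2)+L^{A'}\big)\frac{Y^k}{k!}.
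\end{equation}
The same inequality holds for the starred variables.

Both $S_Le_k(Y)$ and the right side of \eqref{taylor} are polynomials of degree at most $k+2$ in $S_L$ and $Y$. Since $2^k\ll L^{7/10}$ and $\log T=L^2$, the error term in Lemma \ref{liouville} is $T^{-1+o(1)}$ for every $n\leq k+2$. So the averages of these two polynomials over $[T,2T]$ agree with their expectations in the model up to $o(1)$. By (b), the expectation of the right side of \eqref{taylor} in the model is
\[
\ll(\sigma+L^{A'})\frac{(k+2)^{k/2+1}}{k!}
=(\sigma+L^{A'})\,L^{-(1/2+o(1))\log\log L}=o(\sigma).
\]
Using \eqref{taylor} once on each side, we conclude that
\[
\E_T[S_Le^{iY}]=\E\big[(G^*+H^*)e^{iY^*}\big]+o(\sigma).
\]

The variable $H^*$ has mean zero and is independent of $Y^*$, so it contributes nothing. By (b),
\[
\E[G^*e^{iY^*}]=\sigma\big(\E[\cN e^{i\cN}]+o(1)\big)=\sigma\big(ie^{-1/2}+o(1)\big).
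\]
Thus $\E_T|S_L|\gg\sigma$, and \eqref{sigma} gives \eqref{goal}. \qed

\begin{thebibliography}{99}

\bibitem{ABS} R. Aurich, J. Bolte, F. Steiner, \emph{Universal signatures of quantum chaos}, Phys. Rev. Lett. \textbf{73} (1994), 1356--1359.

\bibitem{Be} M. V. Berry, \emph{Semiclassical theory of spectral rigidity}, Proc. Roy. Soc. London A \textbf{400} (1985), 229--251.

\bibitem{BGS} O. Bohigas, M.-J. Giannoni, C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984), 1--4.

\bibitem{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{HB} D. R. Heath-Brown, \emph{The distribution and moments of the error term in the Dirichlet divisor problem}, Acta Arith. \textbf{60} (1992), 389--415.

\bibitem{He} D. A. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. I}, Lecture Notes in Math. \textbf{548}, Springer, 1976.

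\bibitem{JPT} D. Jakobson, I. Polterovich, J. A. Toth, \emph{A lower bound for the remainder in Weyl's law on negatively curved surfaces}, Int. Math. Res. Not. (2008), arXiv:math/0612250.

\bibitem{LS} W. Luo, P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. \textbf{161} (1994), 419--432.

\bibitem{Ma} Y. Maoz, \emph{Smooth linear eigenvalue statistics on random covers of compact hyperbolic surfaces -- a central limit theorem and almost sure RMT statistics}, arXiv:2310.18663.

\bibitem{Na} F. Naud, \emph{Random covers of compact surfaces and smooth linear spectral statistics}, arXiv:2209.07941.

\bibitem{PR} G. Prasad, A. S. Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES \textbf{109} (2009), 113--184.

\bibitem{Rad} M. Radziwi\l\l, \emph{Large deviations in Selberg's central limit theorem}, arXiv:1108.5092.

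\bibitem{Ra1} B. Randol, \emph{The Riemann hypothesis for Selberg's zeta-function and the asymptotic behavior of eigenvalues of the Laplace operator}, Trans. Amer. Math. Soc. \textbf{236} (1978), 209--223.

\bibitem{Ra2} B. Randol, \emph{The length spectrum of a Riemann surface is always of unbounded multiplicity}, Proc. Amer. Math. Soc. \textbf{78} (1980), 455--456.

\bibitem{Ru} Z. Rudnick, \emph{A central limit theorem for the spectrum of the modular domain}, Ann. Henri Poincar\'e \textbf{6} (2005), 863--883.

\bibitem{Ru2} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. \textbf{33} (2023), 1581--1607.

\bibitem{RW} Z. Rudnick, I. Wigman, \emph{On the central limit theorem for linear eigenvalue statistics on random surfaces of large genus}, arXiv:2301.00685.

\bibitem{Se} A. Selberg, \emph{Contributions to the theory of the Riemann zeta-function}, Arch. Math. Naturvid. \textbf{48} (1946), no. 5, 89--155.

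\end{thebibliography}

\end{document}
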